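\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\renewcommand\P{\mathbb{P}}
\newcommand\cH{\mathcal{H}}
\newcommand\fm{\mathfrak{m}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The torsion order of a very general sextic double solid is 60 or 120}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beauville proved that a very general sextic double solid is not stably rational; his proof shows that its torsion order is even. We prove that the torsion order is divisible by $60$ and divides $120$, and we give an explicit example over $\Q$. In particular, any unirational parametrization has degree divisible by $60$. We also prove that the torsion order of a very general quartic threefold is exactly $12$.
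\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an integral projective variety over an algebraically closed field, and let $L$ be its function field. The diagonal gives an $L$-point $\delta$ of $X$. Call a class in $\CH_0(X_L)$ \emph{constant} if it comes from $\CH_0(X)$. The \emph{torsion order} $\Tor(X)$ is the least $N\ge1$ such that $N\delta$ is constant, or $\infty$ if there is none. For smooth complex $X$, it is the least $N$ that kills the zero-cycles of degree $0$ on $X$, modulo rational equivalence, over every extension of $\C$. It is a stable birational invariant, equal to $1$ if $X$ is stably rational. See \cite{CL}.

A \emph{sextic double solid} is a double cover of $\P^3$ branched along a sextic surface, that is, a hypersurface of degree $6$ in $\P(1,1,1,1,3)$ that avoids the vertex.

\subsection*{Previous results}
Using Voisin's specialization method \cite{V1} and a Brauer class of order $2$, Beauville \cite{B} proved that a very general sextic double solid $X$ is not stably rational. His proof gives $2\mid\Tor(X)$. Colliot-Th\'el\`ene and Pirutka \cite{CP2} gave another proof, by reduction to characteristic $2$, which yields examples over number fields. Okada \cite{O1} extended stable irrationality to other weighted hypersurfaces. Schreieder's bound for torsion orders of cyclic covers \cite{S2} gives the factor $2$ for double covers. Recently Voisin \cite{V2} used Beauville's degeneration to show that a smooth sextic double solid stably birational to $X$ is isomorphic to $X$, and that any smooth projective $Y$ stably birational to $X$ has $b_3(Y)\ge b_3(X)$. No smooth complex sextic double solid is known to be unirational \cite{ChT}.

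For a very general quartic threefold, the torsion order is even \cite{CP1} and divides $24$ by Roitman's argument \cite[\S4]{CL}. The general lower bounds of \cite{CL,S2,LS} give only the factor $2$ in this case. To my knowledge, $2$ is the best lower bound stated in the literature for either family.

\subsection*{New results}
Give $x_0,\dots,x_3$ weight $1$ and $y$ weight $3$, and put
\begin{align*}
S_2&=y^2+x_1x_2x_3y+x_0^4(x_1x_2+x_2x_3+x_3x_1)+x_1^5x_2+x_2^5x_3+x_3^5x_1,\\
S_3&=y^2+x_0^6+x_1^5x_2+x_2^5x_3+x_3^5x_1+x_1^2x_2^2x_3^2,\\
S_5&=y^2+x_0^5x_3+x_1^6+x_2^6+x_1^2x_2^2x_3^2+x_1x_2x_3^4.
\end{align*}

\begin{thm}\label{sextic}
Let $X$ be a smooth complex sextic double solid.
\begin{enumerate}
\item[(a)] $\Tor(X)$ divides $120$.
\item[(b)] If $X$ is very general, then $60$ divides $\Tor(X)$.
\item[(c)] $60$ also divides $\Tor(X)$ if $X$ has an equation over $\Z$ congruent to $S_p$ modulo $p$ for $p=2,3,5$. A smooth example is
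\[
105\,S_2+70\,S_3+126\,S_5+120\,(y^2+x_0^6+x_1^6+x_2^6+x_3^6)=0 .
\]
\end{enumerate}
\end{thm}

So the lower bound is exact at every odd prime, and at most a factor $2$ is missing. I do not decide whether the very general value is $60$ or $120$.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{sextic}(b) or (c). Every dominant rational map $\P^3\dashrightarrow X$ has degree divisible by $60$. Every dominant rational map to $X$ from a conic bundle over $\P^2$ has degree divisible by $30$. Moreover, $X$ is not stably birational to any conic or quadric bundle over a projective space.
\end{cor}

For quartic threefolds the same lower bound method is sharp.

\begin{thm}\label{quartic}
The torsion order of every smooth complex quartic threefold divides $12$. For a very general one it equals $12$.
\end{thm}

\subsection*{Method and credits}
For $q=p^n=3,4,5$ we specialize to a singular threefold in characteristic $p$ whose equation involves $x_0$ only through $x_0^q$. Differential forms on such inseparable covers were introduced by Koll\'ar \cite{K} and applied to stable rationality in \cite{T,CP2,O1,O2}. Equations of the shape $ax_0^l+f=0$ occur in \cite{O2}. Chatzistamatiou and Levine \cite{CL} used de Rham--Witt forms to detect prime powers, for complete intersections with $p$ odd or of even dimension.

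We construct the de Rham--Witt form from a closed $2$-form on a lift modulo $q$. The main step, Lemma \ref{local}, shows that any such class extends by zero over any isolated singularity of type $uv=h(w,z)$. This holds in every characteristic and needs no resolution of singularities. The idea of replacing a good resolution by a vanishing statement is due to Schreieder \cite{S1}. The upper bounds use Roitman's osculating lines and, for quartics, osculating conics that meet a fixed line.

\section{Results used}

We use the following properties of torsion orders \cite[\S1]{CL}.
\begin{enumerate}
\item[(T1)] $\Tor$ is unchanged by extension of the algebraically closed ground field.
\item[(T2)] In a flat projective family over $\Z_{(p)}$ with geometrically integral fibres, the torsion order of the geometric special fibre divides that of the geometric generic fibre.
\item[(T3)] In a smooth projective family over an irreducible complex variety, the torsion order of any fibre divides that of a very general fibre.
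\end{enumerate}

Let $k$ be an algebraically closed field of characteristic $p$. Put $q=p^n$ and $\Lambda=W_n(k)$. On smooth $k$-schemes, let $\cH$ be the Zariski sheaf associated with $H^2_{\rm crys}(-/\Lambda)$.
\begin{enumerate}
\item[(H1)] If $\mathcal T$ is a smooth lift of $T$ over $\Lambda$, then $\cH|_T$ is the sheaf of closed $2$-forms on $\mathcal T/\Lambda$ modulo exact forms. The pull-back along a morphism is computed by any local lift of that morphism. In particular $\cH$ vanishes on smooth schemes of dimension $\le1$.
\item[(H2)] $\cH$ is a sheaf with transfers: it is contravariant for finite correspondences. For smooth integral $T$, the group $\cH(T)$ injects into the generic stalk $\cH(k(T))$, and $\cH(T)\to\cH(T\times\P^1)$ is bijective.
\end{enumerate}
Statement (H1) is the comparison of crystalline and de Rham cohomology. For (H2), there is a functorial isomorphism of abelian sheaves $\cH\cong W_n\Omega^2$ by \cite[II.1.4]{I} and \cite[III.1.4]{IR}. The sheaf $W_n\Omega^2$ has the stated properties by \cite[Theorems 5, 6 and 8]{KSY}.

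\section{An obstruction on singular threefolds}

In this section $\mathcal X$ is a flat projective $\Lambda$-scheme that is locally a hypersurface in $\A^4_\Lambda$. We assume that its reduction $X$ is an integral threefold with finite singular set $\Sigma$, and that at each point of $\Sigma$ the Hessian matrix of a local equation of $X$ has rank $\ge2$.

Put $U=X\smallsetminus\Sigma$, and let $\mathcal U\subset\mathcal X$ be the corresponding open subscheme. It is smooth over $\Lambda$. Let $\omega$ be a closed $2$-form on $\mathcal U/\Lambda$, and let $\alpha\in\cH(U)$ be its class.

\begin{lem}\label{local}
Let $T$ be a smooth integral $k$-variety and $g:T\to X$ a morphism sending the generic point into $U$. Let $D\subset T$ be a prime divisor with $g(D)=\{s\}\subset\Sigma$. After replacing $T$ by a neighbourhood of the generic point of $D$, the class $g^*\alpha$ extends to a class $\beta\in\cH(T)$ with $\beta|_D=0$.
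\end{lem}

\begin{proof}
\emph{Step 1: normal form.} Let $\Phi(\xi_1,\dots,\xi_4)$ be a local equation of $\mathcal X$, in affine coordinates vanishing at $s$. The Hessian at $s$ is nondegenerate on some plane. So we may assume that, modulo $p$, the quadratic part of $\Phi(\xi_1,\xi_2,0,0)$ is $\xi_1\xi_2$. Put $w=\xi_3$, $z=\xi_4$ and $B=\Lambda[[w,z]]$.

By Hensel's lemma the equations $\partial_1\Phi=\partial_2\Phi=0$ have a solution $(\xi_1,\xi_2)$ in the maximal ideal of $B$. After translating by it,
\[
\Phi=-h+c_{11}\xi_1^2+c_{12}\xi_1\xi_2+c_{22}\xi_2^2 ,
\]
where $h\in B$, the series $c_{12}$ is a unit, and $c_{11},c_{22}$ are not units. By Hensel's lemma again, the last three terms factor as $uv$, where $u,v,w,z$ are formal coordinates. Thus
\[
A:=\widehat{\mathcal O}_{\mathcal X,s}=B[[u,v]]/(uv-h),\qquad (u,v)=(\partial_1\Phi,\partial_2\Phi).
\]
Since $s$ is an isolated singularity, $h\not\equiv0 \pmod p$. Hence $h$ is not a zero divisor in $B$, and $u,v$ are not zero divisors in $A$.

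\smallskip
\emph{Step 2: splitting $\omega$.} On complete rings we use continuous differentials. The form $\omega$ gives closed forms over $A[1/u]$ and over $A[1/v]$. The module of $1$-forms is free on $\dlog u,dw,dz$ over the first ring, and on $\dlog v,dw,dz$ over the second.

Every element of $A$ is uniquely a sum $\sum_{i\ge0}a_iu^i+\sum_{j>0}b_jv^j$ with $a_i,b_j\in B$. Substituting $v=h/u$, we attach to every form over $A[1/uv]$ a formal expansion $\sum_{i\in\Z}u^i\theta_i$. Here $\theta_i$ is a form in $\dlog u,dw,dz$ with coefficients in $B[1/h]$. The expansion determines the form, and $d$ acts term by term, preserving the index $i$.

Let $\omega_1$ be the part of $\omega$ with $i\ge0$, and $\omega_2$ the part with $i<0$. Compute $\omega_1$ over $A[1/u]$. Compute $\omega_2$ over $A[1/v]$, noting that $\dlog v=\dlog h-\dlog u$ has index $0$. We find that
\begin{itemize}
\item $\omega_1$ is a combination of $\dlog u\wedge dw$, $\dlog u\wedge dz$, $dw\wedge dz$ with coefficients in $B[[u]]$;
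\item $\omega_2$ is a combination of $\dlog v\wedge dw$, $\dlog v\wedge dz$, $dw\wedge dz$ with coefficients in $vB[[v]]$.
\end{itemize}
So $\omega_1$ is a closed form over $R_1=B[[u]][1/u]$, and $\omega_2$ is a closed form over $R_2=B[[v]]$. We have $\omega=\omega_1+\omega_2$ over $A[1/uv]$, and hence over $A[1/u]$.

\smallskip
\emph{Step 3: lifting $g$.} Shrink $T$ so that it is affine and $D$ is smooth and principal. Choose a smooth lift $\mathcal T$ over $\Lambda$. Let $V$ be its local ring at the generic point of $D$, and let $\pi\in V$ lift an equation of $D$. Let $\widehat V$ be the $\pi$-adic completion, and put $P=\widehat V[1/\pi]$. Write $\Omega^j_{\widehat V}$ and $\Omega^j_P$ for $\Omega^j_{V/\Lambda}\otimes\widehat V$ and $\Omega^j_{V/\Lambda}\otimes P$.

The map $g$ induces a local homomorphism $A\to\widehat V/p$. Suppose it kills both $u$ and $v$. Then $\partial_1\Phi$ and $\partial_2\Phi$ vanish on the image of $g$. Since $A/(p,u,v)=k[[w,z]]/(h)$ has dimension $1$, a dense open subset of $T$ maps to a smooth curve in $U$. So $g^*\alpha=0$ by (H1) and (H2), and we take $\beta=0$. By symmetry we may now assume that $u$ has nonzero image.

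Since $\mathcal U$ is smooth, $g$ lifts at the generic point to $\tilde g:\Spec V[1/\pi]\to\mathcal U$. The closed form $\theta=\tilde g^*\omega$ represents $g^*\alpha$ there. The affine coordinates at $s$ are sent into $\pi V+pV[1/\pi]$. As $p$ is nilpotent, power series in such elements converge in $P$. So $\tilde g$ extends to a continuous map $A\to P$. It sends $u$ to a unit, because $P/p$ is a field. Therefore
\[
\theta=\tilde g^*\omega_1+\tilde g^*\omega_2\quad\text{in }\Omega^2_P .
\]

\smallskip
\emph{Step 4: removing the poles.} Put
\[
N=\pi\,\Omega^2_{\widehat V}+d\pi\wedge\Omega^1_{\widehat V}=\pi\,\Omega^2_{\widehat V}(\log\pi).
\]
There are no relations among the coordinates of $R_1$, or among those of $R_2$. So we can choose continuous maps $g_i:R_i\to P$, congruent to $\tilde g$ modulo $p$, that send $w,z$ and (for $i=2$) $v$ into $\pi\widehat V$, and (for $i=1$) send $u$ to a power of $\pi$ times a unit of $\widehat V$. Then $dw$ and $dz$ pull back into $\pi\Omega^1_{\widehat V}(\log\pi)$, while $\dlog u$ and $dv$ pull back into $\Omega^1_{\widehat V}(\log\pi)$. Every term of $\omega_i$ contains $dw$ or $dz$. Hence $g_i^*\omega_i\in N$.

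We check that $\tilde g^*\omega_i-g_i^*\omega_i$ is exact. For each of the three coordinates $\zeta$ of $R_i$, write $\tilde g(\zeta)=g_i(\zeta)+p\varepsilon_\zeta$. Taylor expansion defines a map $R_i\to P[[t]]$ with $\zeta\mapsto g_i(\zeta)+t\varepsilon_\zeta$. Write the pull-back of $\omega_i$ as $\sum_m t^m(\eta_m+dt\wedge\gamma_m)$. It is closed, so $m\eta_m=d\gamma_{m-1}$ for $m\ge1$. Set $t=p$. Since $p^m/m\in\Z_{(p)}$, we get
\[
\tilde g^*\omega_i-g_i^*\omega_i=\sum_{1\le m<n}p^m\eta_m=d\Big(\sum_{1\le m<n}\frac{p^m}{m}\gamma_{m-1}\Big).
\]

Thus $\theta-d\gamma\in N$ for some $\gamma\in\Omega^1_P$. We have $\Omega^1_P=\Omega^1_V[1/\pi]+\pi\Omega^1_{\widehat V}$ and $d(\pi\Omega^1_{\widehat V})\subset N$. So we may take $\gamma\in\Omega^1_V[1/\pi]$. Then $\theta-d\gamma$ lies in $\Omega^2_V[1/\pi]\cap\Omega^2_{\widehat V}=\Omega^2_V$. It is closed, and it restricts to zero on the smooth lift $\{\pi=0\}$ of $D$. Its class is the required $\beta$.
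\end{proof}

\begin{prop}\label{obstruction}
The order of $\alpha$ in $\cH(U)$ divides $\Tor(X)$.
\end{prop}

\begin{proof}
Let $L=k(X)$. A closed point of $U_L$ spreads out to a finite correspondence from a dense open subset of $U$ to $U$. Pulling back $\alpha$ gives an element of $\cH(L)$. Assign the value $0$ to the points of $\Sigma_L$. This defines a homomorphism $e:Z_0(X_L)\to\cH(L)$. We claim that $e$ factors through $\CH_0(X_L)$.

Let $C$ be the normalization of an integral curve in $X_L$, with its map $\nu:C\to X_L$. Let $\varphi:C\to\P^1_L$ be finite. We must show that $e(\nu_*\operatorname{div}\varphi)=0$. The curve $C$ is regular and $k$ is perfect. So, over a dense open $U'\subset U$, these data spread out to a smooth $k$-variety $T$, a finite flat map $\varphi:T\to U'\times\P^1$, and a morphism $g:T\to X$. The generic point of $T$ maps into $U$, since $\Sigma_L$ is finite.

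Apply Lemma \ref{local} at the finitely many points of $C$ over $\Sigma$. The local extensions glue by (H2). After shrinking $U'$, the class $g^*\alpha$ therefore extends to $\beta\in\cH(T)$, and $\beta$ restricts to zero at those points.

Each closed point $c\in C$ gives, after shrinking $U'$, a finite correspondence from $U'$ to $T$. The pull-back of $\beta$ along it is $e(\nu_*c)$. This holds by functoriality if $c$ lies over $U$, and both sides vanish otherwise. Let $\varphi_*\beta\in\cH(U'\times\P^1)$ be the transfer of $\beta$. Then
\[
e(\nu_*\operatorname{div}\varphi)=(\varphi_*\beta)|_{U'\times0}-(\varphi_*\beta)|_{U'\times\infty}.
\]
This is zero by (H2), which proves the claim.

Now $e$ kills constant classes, because $\cH(\Spec k)=0$. Also $e(\delta)$ is the image of $\alpha$ in $\cH(L)$, which has the same order as $\alpha$ by (H2).
\end{proof}

\section{Lower bounds in characteristic $p$}

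Let $a=3$ or $a=1$. Let $F(x_0,\dots,x_3,y)$ be a form of degree $a+3$ over $k$, where $y$ has weight $a$. If $a=3$, we require the coefficient of $y^2$ to be nonzero. Then $X=\{F=0\}\subset\P(1,1,1,1,a)$ is covered by the standard charts $\A^4$. In this section, subscripts on $F$ denote partial derivatives.

The punctured cone over $X$ is locally the product of a chart with $\mathbb G_m$. So at a singular point the Hessian of $F$ has the same rank as that of an affine equation. In characteristic $2$ the Hessian is alternating, so it has rank $\ge2$ whenever it is nonzero.

\begin{prop}\label{criterion}
Suppose that
\begin{enumerate}
\item[(i)] $x_0$ occurs in $F$ only through $x_0^q$;
\item[(ii)] $X$ has finitely many singular points, and the Hessian has rank $\ge2$ at each of them;
\item[(iii)] the coefficient $c$ of $(x_1x_2x_3y)^{p-1}$ in $F^{p-1}$ is nonzero.
\end{enumerate}
Then $X$ is integral and $q$ divides $\Tor(X)$.
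\end{prop}

\begin{proof}
By (ii), $X$ is normal. It is connected, hence integral. Lift $F$ to $\Lambda$, preserving (i), and let $\mathcal X$ be the resulting hypersurface. Since $q=0$ in $\Lambda$, we have $F_0=0$.

On the smooth locus of the punctured cone over $\mathcal X$, consider the $4$-form $\Res(dx_0\wedge\dots\wedge dx_3\wedge dy/F)$. It has weight $1$. The vector field $\partial/\partial x_0$ and the Euler field are both tangent to the cone. Contracting with both gives a $2$-form of weight $0$ that is killed by contraction with the Euler field. It descends to a $2$-form $\omega$ on $\mathcal U$.

At a smooth point of the chart $x_3=1$, one of $F_1,F_2,F_y$ is a unit. Suppose it is $F_y$; the other cases are the same. Then
\[
\omega=\pm\,dx_1\wedge dx_2/F_y .
\]
Because $F_0=0$, both $dy$ and $d(F_y)$ are combinations of $dx_1$ and $dx_2$. So $d\omega=0$ on this dense chart, and hence on $\mathcal U$. By Proposition \ref{obstruction}, it remains to show that the class $\alpha$ of $\omega$ has order $q$.

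Let $G$ be the reduction of $F|_{x_0=0}$ modulo $p$, and let $Y\subset X$ be the surface $x_0=0$. If $G$ had a repeated factor, then $G^{p-1}$ would be divisible by the $p$-th power of that factor. It would then lie in $(x_1^p,x_2^p,x_3^p,y^p)$, contrary to (iii). So a general point $o$ of a component of $Y$ is smooth on $Y$, and hence on $X$. After permuting $x_1,x_2,x_3$, we may assume that $o$ lies in the chart $x_3=1$. Near $o$, modulo $p$,
\[
\omega|_Y=\pm\Res(\mu/G),\qquad \mu=dx_1\wedge dx_2\wedge dy .
\]
This form does not vanish at $o$.

For degree reasons, the only monomial of $G(x_1,x_2,1,y)^{p-1}$ with all three exponents $\equiv-1\pmod p$ is $(x_1x_2y)^{p-1}$. So the Cartier operator $\mathsf C$ satisfies
\[
\mathsf C(\mu/G)=G^{-1}\mathsf C(G^{p-1}\mu)=c^{1/p}\mu/G .
\]
Since $\mathsf C$ commutes with residues, $\mathsf C^n(\omega|_Y)$ does not vanish at $o$.

Choose local coordinates $s,t$ at $o$ on the lift $\{x_0=0\}\subset\mathcal X$ of $Y$. The nonvanishing just proved says that the coefficient of $(st)^{q-1}ds\wedge dt$ in the restriction of $\omega$ is a unit of $\Lambda$. In an exact form this coefficient is a multiple of $q$, hence zero. Taking this coefficient therefore defines a homomorphism $\cH(U)\to\Lambda$ that sends $\alpha$ to a unit. So $\alpha$ has order $q$.
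\end{proof}

For quartics we write $x_4$ for $y$, and put
\begin{align*}
Q_2&=x_0^4+x_1x_2x_3x_4+x_1^3x_2+x_2^3x_3+x_3^3x_4+x_4^3x_1,\\
Q_3&=x_0^3x_4+x_1^4+x_2^4+x_3^4+x_1x_2x_3x_4+x_1x_2x_4^2 .
\end{align*}

\begin{lem}\label{examples}
Proposition \ref{criterion} applies to $S_2$ and $Q_2$ with $q=4$, to $S_3$ and $Q_3$ with $q=3$, and to $S_5$ with $q=5$.
\end{lem}

\begin{proof}
Condition (i) is clear. For $S_2,S_3,S_5,Q_2,Q_3$, the coefficient in (iii) is $1,2,6,1,1$ respectively. We check (ii).

\smallskip
\emph{$F=S_2$, $p=2$.} At a singular point $F_y=x_1x_2x_3=0$. By cyclic symmetry assume $x_3=0$. Then
\begin{gather*}
F=y^2+x_1x_2(x_0+x_1)^4,\qquad F_1=x_2(x_0+x_1)^4,\qquad F_2=x_1(x_0+x_1)^4,\\
F_3=x_1x_2y+x_0^4(x_1+x_2)+x_2^5 .
\end{gather*}
If $x_1=x_2=0$, the point is $(1:0:0:0:0)$, and $F_{12}\ne0$ there. Otherwise $x_0=x_1$, $y=0$ and $x_1^5+x_1^4x_2+x_2^5=0$. This gives finitely many points, and $F_{3y}=x_1x_2\neq0$ at each.

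\smallskip
\emph{$F=S_3$, $p=3$.} At a singular point $y=0$. If $x_1=0$, then $F_1=0$, $F_3=0$ and $F=0$ give in turn $x_3=x_2=x_0=0$. So by symmetry $x_1x_2x_3\ne0$. Put $M=(x_1x_2x_3)^2$ and $m_i=x_i^5x_{i+1}/M$, with indices cyclic in $\{1,2,3\}$. The equations $F_1=F_2=0$ give $m_3=m_1+1$ and $m_2=m_1-1$. Also $m_1m_2m_3=1$. So the $m_i$ take finitely many values. Their exponent vectors span a lattice of rank $2$, so there are finitely many $(x_1:x_2:x_3)$. For each, $F=0$ leaves finitely many $x_0$. At these points $F_{yy}=2$, $F_{1y}=0$ and $x_1^2F_{11}=2(m_1+1)M=2m_3M\neq0$.

\smallskip
\emph{$F=S_5$, $p=5$.} At a singular point $y=0$. On $x_3=0$ we have $(F_1,F_2,F_3)=(x_1^5,x_2^5,x_0^5)$, so there is no singular point there. On $x_3=1$, the polynomials $F_1,F_2\in k[x_1,x_2]$ have leading forms $x_1^5,x_2^5$. So they have finitely many common zeros, and $F=0$ then determines $x_0$. The Hessian has a diagonal block $F_{yy}=2$. Its entries $F_{11}=2x_2^2$ and $F_{12}=4x_1x_2+1$ never vanish together. So its rank is at least $2$.

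\smallskip
\emph{$F=Q_2$, $p=2$.} If $x_1=0$ at a singular point, then the vanishing of $F_4,F_3,F_1,F$ gives in turn $x_3=x_2=x_4=x_0=0$. So by symmetry $M=x_1x_2x_3x_4\ne0$, and $F_{13}=x_2x_4\ne0$. Put $m_i=x_i^3x_{i+1}/M$, with indices cyclic in $\{1,2,3,4\}$. The equations $F_i=0$ say that $m_i+m_{i-1}=1$. Since $\prod m_i=1$, we get $m_1(m_1+1)=1$. The exponent vectors of the $m_i$ span a lattice of rank $3$, so the singular set is finite.

\smallskip
\emph{$F=Q_3$, $p=3$.} On $x_4=0$ we have $F_i=x_i^3$ for $i=1,2,3$. Where these vanish, $F_4=x_0^3\neq0$. On $x_4=1$, the polynomials $F_1,F_2,F_3$ have leading forms $x_1^3,x_2^3,x_3^3$, so the singular set is finite. The Hessian in $x_1,x_2,x_3$ has zero diagonal and off-diagonal entries $x_3+1,x_2,x_1$. It has rank $\ge2$ except at $(0,0,-1)$, where $F_3\ne0$.
\end{proof}

\section{Upper bounds}

In this section $X$ is a smooth complex threefold and $L=\C(X)$. We use localized top Chern classes \cite[\S14.1]{F}. They give a zero-cycle of the expected degree on the zero scheme of a section, even when that scheme has excess dimension.

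\begin{prop}\label{upper6}
If $X$ is a sextic double solid, then $\Tor(X)$ divides $120$.
\end{prop}

\begin{proof}
Write $X$ as $y^2=f(x)$. It is a Cartier divisor in the total space $E$ of $\mathcal O_{\P^3}(3)$. Over any extension $L'$ of $\C$, the group $\CH_1(E_{L'})\cong\CH_0(\P^3_{L'})$ is generated by the fibre over a complex point. So the intersection of $X_{L'}$ with any $1$-cycle is a multiple of one constant class $h$, of degree $2$.

Write $\delta=(x,y_0)$, where $y_0\ne0$. Let $v$ range over a complement of the line $Lx$ in $L^4$. Extracting a square root up to order $3$ in $t$ gives
\[
f(x+tv)=\big(y_0+g_1(v)t+g_2(v)t^2+g_3(v)t^3\big)^2+r_4(v)t^4+r_5(v)t^5+r_6(v)t^6,
\]
where $g_i$ and $r_i$ are forms of degree $i$ over $L$. The scheme $Z=\{r_4=r_5=0\}\subset\P^2_L$ carries a zero-cycle of degree $20$.

Let $v$ be a closed point of $Z$, with residue field $L'$. The map $t\mapsto(x+tv,\ y_0+\sum g_i(v)t^i)$ extends to an embedding $\P^1_{L'}\to E_{L'}$ sending $0$ to $\delta$. The bundle $\mathcal O_E(X)$ has degree $6$ on this curve, and the equation of $X$ restricts to $-r_6(v)t^6$. So the intersection class is $6\delta$. This also holds if $r_6(v)=0$, since the curve then lies in $X_{L'}$.

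Hence $6\delta=3h$ in $\CH_0(X_{L'})$. Push forward to $X_L$ and sum over the zero-cycle on $Z$. We get $120\,\delta=60\,h$.
\end{proof}

\begin{prop}\label{upper4}
If $X=\{F=0\}\subset\P^4$ is a quartic, then $\Tor(X)$ divides $12$.
\end{prop}

\begin{proof}
By (T3) we may assume that $X$ is general. Choose a line $\ell\subset X$ and a hyperplane $\Pi\supset\ell$, both over $\C$. Let $\hat\ell\subset\hat\Pi$ be the underlying vector spaces. For a vector $x$ representing a point of $X\smallsetminus\Pi$, write
\[
F(x+\tau)=f(\tau)=f_1(\tau)+\dots+f_4(\tau)\qquad(\tau\in\hat\Pi),
\]
with $f_i$ homogeneous of degree $i$. Consider the open conditions:
\begin{enumerate}
\item[(a)] $f_1,\dots,f_4$ have no common zero on $\Pi$, that is, no line of $X$ passes through $x$;
\item[(b)] $f_1,f_2$ have no common zero on $\ell$.
\end{enumerate}
They can be satisfied, since the only constraint on the $f_i$ is $f_4|_\ell=0$. The variety of tuples $(F,\ell,\Pi,x)$ is irreducible. It dominates the space of quartics, since every quartic threefold contains a line. So we may assume that (a) and (b) hold when $x\in L^5$ represents $\delta$.

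Let $h$ be the constant class cut on $X$ by a line of $\P^4$. The scheme $f_1=f_2=f_3=0$ in $\Pi_L$ has degree $6$. Each of its points gives a line that cuts out $4\delta$. So $24\,\delta=6h$, which is Roitman's relation. We will show that $924\,\delta$ is also constant. This suffices, because $\gcd(24,924)=12$.

\smallskip
\emph{Conics meeting $\ell$.} For $(\tau,c,w)\in\hat\Pi\times\A^1\times\hat\ell$, put
\[
\Gamma(t_0,t_1)=(t_0+ct_1)(t_0x+t_1\tau)+t_1^2w .
\]
Give $\tau,c$ weight $1$ and $w$ weight $2$. The coefficient $e_j$ of $t^j$ in the power series $f\big(t\tau+t^2w/(1+ct)\big)$ has weight $j$. Let
\[
Z=\{e_1=\dots=e_6=0\}\subset\P(1^5,2^2)_L .
\]
By (b), $Z$ avoids the singular line $\tau=c=0$. By B\'ezout's theorem, applied on the degree $4$ cover $\P^6\to\P(1^5,2^2)$, the localized top Chern class on $Z$ has degree $6!/4=180$.

\smallskip
\emph{The trivial solution.} The point $o$ given by $\tau=w=0$, $c=1$ lies on $Z$. We claim that it is isolated and has multiplicity $48$.

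Work in the chart $c=1$ and put $\sigma=t^2/(1+t)$. The rational functions $t,t^2,t^3,t^4,\sigma,\sigma^2$ are linearly independent. Each has the form $tR(t)/(1+t)^2$ with $\deg R\le5$. So they give a basis of $tL[[t]]/(t^7)$. Write
\[
f(t\tau+\sigma w)\equiv a_1t+\dots+a_4t^4+b_1\sigma+b_2\sigma^2\pmod{t^7}.
\]
Then $Z$ is defined by the $a_i$ and $b_i$. Let $\fm$ be the maximal ideal of $L[[\tau,w]]$, and let $I$ be the ideal generated by the two coordinates of $w$. Since $t\sigma=t^2-\sigma$, the functions $t^j\sigma$ with $j\le3$ lie in the span of $t,\dots,t^4,\sigma$. Therefore
\[
a_i\equiv f_i(\tau)\bmod I,\qquad b_1\equiv f_1(w)\bmod\fm I,\qquad b_2\equiv f_2(w)\bmod\fm I^2 .
\]
By (b), we have $I=(b_1,w')$ for a linear coordinate $w'$ on $\hat\ell$, and $b_2$ is a unit times $w'^2$ modulo $b_1$. So the completed local ring of $Z$ at $o$ is $L[[\tau,w']]/(w'^2,a_1,\dots,a_4)$. By (a), its length is
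\[
2\cdot\dim_L L[[\tau]]/(f_1,\dots,f_4)=2\cdot24=48 .
\]
This proves the claim. Hence $Z\smallsetminus\{o\}$ carries a zero-cycle of degree $132$.

\smallskip
\emph{The other solutions.} Take a closed point of $Z\smallsetminus\{o\}$, with residue field $L'$. It is represented by a triple $(\tau,c,w)$ over $L'$, because some coordinate of weight $1$ is nonzero. The binary octic $F(\Gamma)$ is divisible by $t_1^7$. It is also divisible by $t_0+ct_1$, since $F(w)=0$. So
\[
F(\Gamma)=\lambda\,t_1^7(t_0+ct_1)\quad\text{for some }\lambda\in L' .
\]
The map $\Gamma$ has no base point. Otherwise, over an algebraic closure, $\Gamma=m\Gamma'$ with $m$ and $\Gamma'$ linear and $m(1,0)\neq0$. The quartic $F(\Gamma')$ would be divisible by $t_1^7$, hence zero. By (a), $\Gamma'$ would define the constant map to $\delta$. This forces $\tau=w=0$, a contradiction.

So $\Gamma_*[\P^1]$ is a $1$-cycle of degree $2$ in $\P^4_{L'}$. Intersecting it with $X$ gives
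\[
2h=7\delta+[w]\quad\text{in }\CH_0(X_{L'}).
\]
As before, this also holds when $\lambda=0$. The point $[w]\in\ell(L')$ is rationally equivalent to a fixed complex point of $\ell$. Push forward to $X_L$ and sum over the zero-cycle of degree $132$. We find that $7\cdot132\,\delta=924\,\delta$ is constant.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{sextic}]
Part (a) is Proposition \ref{upper6}.

For (c), the equation defines a flat projective family over $\Z_{(p)}$ for each of $p=2,3,5$. By Proposition \ref{criterion} and Lemma \ref{examples}, the geometric special fibres are integral, with torsion orders divisible by $4$, $3$ and $5$ respectively. By (T1) and (T2), $60$ divides $\Tor(X)$. The displayed equation reduces to $S_p$ modulo $p$ for $p=2,3,5$. Modulo $7$ it reduces to the smooth threefold $y^2+\sum x_i^6=0$, so it is smooth over $\Q$.

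Part (b) follows from this example and (T3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{quartic}]
The upper bound is Proposition \ref{upper4}. The quartic forms over $\Z$ congruent to $Q_2$ modulo $2$ and to $Q_3$ modulo $3$ are Zariski dense among all quartic forms. So one of them is smooth over $\Q$. Its torsion order is divisible by $4$ and by $3$, by Proposition \ref{criterion}, Lemma \ref{examples}, (T1) and (T2). Now apply (T3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Y$ be a smooth projective variety with a morphism to $\P^m$ whose generic fibre is a smooth quadric of positive dimension. We first show that $\Tor(Y)$ divides $2$. Cut the generic fibre by a general line and take the closure. This gives a correspondence $W$ from $\P^m$ to $Y$. Over $\C(Y)$, let $b\in\P^m$ be the image of the diagonal point $\delta_Y$. The fibre over $b$ is a smooth quadric with the rational point $\delta_Y$, so its $\CH_0$ is $\Z$. Hence $2\delta_Y=W_*b$. This class is constant, because $b$ is rationally equivalent to a complex point of $\P^m$. So $\Tor(Y)\mid2$, and $Y$ is not stably birational to $X$.

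Now let $Y\dashrightarrow X$ be a dominant map of degree $e$ from a smooth projective threefold with finite torsion order. After blowing up $Y$, we may assume that it is a morphism $\rho$. Over any extension of $\C$, the map $\rho_*\rho^*$ is multiplication by $e$ on $\CH_0$. Hence $\Tor(X)$ divides $e\Tor(Y)$. Apply this with $Y$ rational, where $\Tor(Y)=1$, and with $Y$ a conic bundle over $\P^2$, where $\Tor(Y)\mid2$.
\end{proof}

\end{document}
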